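\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,slashed,geometry,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Lb}{{\underline L}}
\newcommand{\ab}{\underline\alpha}
\newcommand{\yb}{\underline y}
\newcommand{\Yb}{\underline Y}
\newcommand{\Kb}{\underline K}
\newcommand{\eb}{\underline e}
\newcommand{\hb}{\underline h}
\newcommand{\sD}{\slashed D}
\newcommand{\sj}{\slashed j}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\E}{\mathbf E}
\newcommand{\hh}{\mathsf h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
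\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\ls}{\lesssim}

\begin{document}
\title[MKG on black holes with arbitrary charge]{Nonlinear stability for the Maxwell Klein Gordon equations on black holes with arbitrary charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Coulomb fields of arbitrary charge are nonlinearly asymptotically stable solutions of the massless Maxwell Klein Gordon equations on every Schwarzschild or subextremal Reissner--Nordstr\"om exterior. No symmetry is assumed. The stability extends to every source-free Maxwell field, of any size, whose data are Coulomb outside a compact set. We obtain peeling estimates up to the event horizon and null infinity. The radiation field decays like $\tau^{-1/2+}$, where $\tau^{-1/2}$ is the rate of the linearized problem at large charge.
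\end{abstract}
\maketitle

\section{Introduction}

The massless Maxwell Klein Gordon (MKG) equations for a complex scalar field $\phi$ and an electromagnetic field $F=dA$ are
\begin{equation}\label{MKG}
\nabla^aF_{ab}=\Im(\overline\phi D_b\phi),\qquad D^aD_a\phi=0,\qquad D=\nabla+iA.
\end{equation}
We study them outside a fixed black hole with metric
\begin{equation}\label{metric}
g=-\mu\,dt^2+\mu^{-1}dr^2+r^2g_{\mathbb S^2},\qquad \mu=\frac{(r-r_+)(r-r_-)}{r^2},\qquad 0\le r_-<r_+.
\end{equation}
For every real $Q$ the Coulomb field $\phi=0$, $A^Q=(Q/r)\,dt$ is a stationary solution. Since the coupling constant is one, $Q$ is the product of the charges of the scalar field and of the hole. It is independent of $r_\pm$.

On Minkowski space, peeling for small charged data is due to Lindblad and Sterbenz \cite{LS}. Bieri, Miao and Shahshahani \cite{BMS} gave a gauge invariant proof in the double null foliation, with curved backgrounds as a stated motivation. Yang \cite{Ya} allowed an arbitrary Maxwell field, Yang and Yu \cite{YY} allowed arbitrary data, and Kauffman and Lindblad \cite{KL} coupled small solutions to gravity. In all these results the charge leaves every bounded region.

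A black hole keeps its charge. The scalar field then moves for all time in a long range potential, from which it can extract energy by superradiance. The linear Maxwell equations on black holes are treated in \cite{Bl,ST}, and the Born--Infeld equations in \cite{Pa}. For \eqref{MKG}, Van de Moortel \cite{VdM} proved decay in spherical symmetry for small $Q$. The preprint \cite{GMA} treats small data without symmetry when $Q$ is zero or small, and larger $Q$ conditionally on linear estimates.

For large $Q$ the available results are linear. Following the physics literature \cite{HP,Ho}, Gajic \cite{Ga1,Ga2} proved integrated decay and precise tails for the charged scalar equation near extremality. Away from extremality, for large $Q$, his results assume mode stability. With a positive cosmological constant, charged scalar fields can have growing modes \cite{BH}. Our aim is to prove nonlinear stability for all $Q$ and all metrics \eqref{metric}, without symmetry and without a spectral assumption.

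\subsection{Statement of the result and outline of the strategy}
The notation is defined in Section \ref{sec:notation}. Briefly, $u,v$ are null coordinates, $\tau=\min(u,v)$, $\cD=\{\tau\ge1\}$ and $\Sigma_1=\{\tau=1\}$. We write $\psi=r\phi$, and $\alpha,\ab,\rho,\sigma$ are the null components of $r^{-2}g$-normalized curvature on the unit sphere. The charge $q$ is the spherical mean of $\rho$, and $\rho^\circ=\rho-q$. The norm $\|\cdot\|_N$ counts $N$ angular derivatives.

\begin{theorem}\label{main}
Let $0<\delta\le10^{-3}$ and $\gamma=\frac12-24\delta$. There is $N=N(\delta)$ with the following property. Assume one of the following.
\begin{enumerate}[(i)]
\item $(\phi,A)$ is a smooth solution near $\Sigma_1$ in $\cD$, with $|q(1,1)|\le\Lambda$ and
\begin{equation}\label{data}
\sup_{\Sigma_1}\|(\psi,\sD\psi,\rho^\circ,\sigma)\|_N+\sup_{u=1}\big(r^2\|D_L\psi\|_N+r^{\frac32-\delta}\|\alpha\|_N\big)+\sup_{v=1}\mu^{-1}\|(D_\Lb\psi,\ab)\|_N\le\ep.
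\end{equation}
Here $\Lambda$ is arbitrary, and $\ep$ is small in terms of $\Lambda,\delta,r_\pm$.
\item $F^0=dA^0$ is any smooth source-free Maxwell field whose data on $\{t=0\}$ are Coulomb outside a compact shell $\mathcal K$. The Cauchy data of $(\phi,A)$ are smooth and are those of Coulomb solutions outside $\mathcal K$. In some gauge they are sufficiently close in $H^{N+5}(\mathcal K)$ to the data of $(0,A^0)$.
\end{enumerate}
Then the solution extends smoothly to $\cD$, including the event horizon. There is a number $Q_\infty$ such that in $\cD$
\begin{equation}\label{decay}
\begin{aligned}
&|\psi|+|\sD\psi|\ls\ep\,\tau^{-\gamma},&\qquad&|\rho-Q_\infty|+|\sigma|\ls\ep\,\tau^{-\gamma},\\
&|D_L\psi|\ls\ep\,\tau^{1-\gamma}(rv)^{-1},&&|\alpha|\ls\ep\,r^{-1}v^{-\gamma},\\
&|D_\Lb\psi|\ls\ep\,\mu\tau^{-\gamma},&&|\ab|\ls\ep\,\mu\tau^{-\gamma},
\end{aligned}
\end{equation}
and
\begin{equation}\label{integrated}
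\iint_\cD v^{2\gamma}\,\frac{\mu}{r^2}\,\sup_{\mathbb S^2}\big|(\psi,\sD\psi,\rho^\circ,\sigma)\big|^2\,du\,dv\ls\ep^2 .
\end{equation}
In case (i), $|Q_\infty-q(1,1)|\ls\ep^2$. In case (ii), $\ep$ is replaced by a constant depending on $F^0$.
\end{theorem}

If $r^2|\alpha|$ is bounded on $\Sigma_1$, as it is in case (ii), the proof gives $\alpha$ the same decay as $D_L\psi$. In an orthonormal frame this is the full peeling $r^{-1},r^{-2},r^{-3}$ for $F$. For $|Q|>\frac12$, the linear tails in \cite{Ga2} are $\tau^{-1/2}$ at null infinity and $\tau^{-1}$ at fixed $r$. So the bound on $\psi$ at null infinity and the weight in \eqref{integrated} match the linear rates up to $O(\delta)$.

There are three difficulties. The first is superradiance. Instead of an integral transform of Whiting type \cite{Wh}, we exclude modes by an explicit monotone current for the radial equation (Lemma \ref{lem:current}). Frequency dependent currents are standard, see \cite{DRS}. The one used here is built from the null derivatives $D_L\psi$ and $D_\Lb\psi$, and it also controls the limit of zero frequency.

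The second difficulty is that for $|Q|>\frac12$ the stationary solutions behave like $r^{1/2\pm i\nu}$, with $\nu$ real. Our linear estimate for the low spherical harmonics then loses a small power of $\tau$, so even a small error in $Q$ cannot be absorbed. We linearize around the charge at the top of the bootstrap region. The remaining coefficients decay, and this pays for the loss.

The third difficulty is that $D_\Lb\psi$ is not known to be integrable in time. We remove the terms it produces in the outgoing energy identity by correcting $D_L\Phi$ with a quadratic expression. We also show that $\ab$ is integrable.

As in \cite{BMS}, the energy estimates are gauge invariant and are carried out on null cones. They combine the red-shift and $r^p$ multipliers of Dafermos and Rodnianski \cite{DR1,DR2} with Morawetz multipliers as in \cite{BS,Bl}. We commute only with rotations.

\subsection{Structure of the paper}
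Section \ref{sec:notation} contains the equations, the commutation formulas and the energy estimate. For the scalar field this estimate has a remainder of order zero. Section \ref{sec:coulomb} proves the linear estimate that controls the remainder. Section \ref{sec:proof} proves Theorem \ref{main}.

\section{Notation and preliminaries}\label{sec:notation}

\subsection{Coordinates and weights}
By scaling we take $r_+=1$. Put $V=\mu/r^2$ and $m=r\,d\mu/dr$, so that
\begin{equation}\label{mmu}
\frac m\mu=\frac{r_+}{r-r_+}+\frac{r_-}{r-r_-},\qquad m\approx\frac1r .
\end{equation}
In the exterior $V$ has one critical point, a nondegenerate maximum at the photon sphere $r=r_p$. Define $x$ by $dx=dr/\mu$ and $x(r_p)=0$. A prime denotes $\partial_x$. Set
\[
u=\tfrac12(t-x),\quad v=\tfrac12(t+x),\quad L=\partial_v=\partial_t+\partial_x,\quad \Lb=\partial_u=\partial_t-\partial_x,\quad \zeta=\min(x^2,1).
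\]
With $x_\pm=\max(\pm x,0)$ we have $v=\tau+x_+\approx\tau+r$ on $\cD$, and $\mu\approx e^{-\kappa_0x_-}$ for some $\kappa_0>0$.

\subsection{Regions}
The region $\cD$ includes its portion of the event horizon $u=\infty$, where $L$ and $\mu^{-1}\Lb$ are smooth. We prove estimates on rectangles $\cR=[1,u_*]\times[1,v_*]$, and $\iint$ denotes the integral over $\cR$ with respect to $du\,dv$. Implicit constants may depend on $r_-,\Lambda,\delta,N$, but never on $u_*,v_*$.

\subsection{The equations}
All angular operators refer to the unit sphere. Let $\sD$ be the angular part of $D$ and $\Delta_A$ its Laplacian. Define
\[
\alpha=F(L,\cdot)|_{\mathbb S^2},\quad \ab=F(\Lb,\cdot)|_{\mathbb S^2},\quad F(\Lb,L)=2V\rho,\quad F|_{\mathbb S^2}=\sigma\,\mathrm{vol},\quad j=\Im(\overline\psi D\psi).
\]
We write $\sj$ for the angular part of $j$, and ${}^\circ$ for subtraction of the spherical mean. The Coulomb field has $\rho=Q$. Since $F$ is exact, $\sigma$ has mean zero. With $\nabla^\perp\sigma$ the divergence of $\sigma\,\mathrm{vol}$, the system \eqref{MKG} becomes
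\begin{gather}
D_\Lb D_L\psi=V(\Delta_A-m+i\rho)\psi,\qquad D_LD_\Lb\psi=V(\Delta_A-m-i\rho)\psi,\label{KG}\\
L\rho=-\dv\alpha-j_L,\qquad \Lb\rho=\dv\ab+j_\Lb,\qquad L\sigma=\curl\alpha,\qquad \Lb\sigma=\curl\ab,\label{M1}\\
\Lb\alpha=V(-\nabla\rho+\nabla^\perp\sigma-\sj),\qquad L\ab=V(\nabla\rho+\nabla^\perp\sigma-\sj).\label{M2}
\end{gather}
These imply the Fackerell--Ipser equations \cite{FI} with sources:
\begin{equation}\label{FI}
\begin{aligned}
(\Lb L-V\Delta)\rho&=V\dv\sj-\Lb j_L=-\Im(\overline{D_\Lb\psi}D_L\psi)-V\rho|\psi|^2,\\
(\Lb L-V\Delta)\sigma&=-V\curl\sj=-V\big(2\Im(\overline{\sD_1\psi}\sD_2\psi)+\sigma|\psi|^2\big).
\end{aligned}
\end{equation}

We treat two kinds of scalars $\Phi$ together. For a \emph{charged} scalar we put $\cP=D_\Lb D_L-V(\Delta_A-m+i\rho)$. An \emph{uncharged} scalar has spherical mean zero, $D$ acts on it as the ordinary derivative, and $\cP=\Lb L-V\Delta$.

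\subsection{Vector fields and commutation relations}
Let $\Omega_1,\Omega_2,\Omega_3$ be the rotations, and let $D^I$ be a product of $|I|$ of the operators $D_{\Omega_i}$. Put $\|\Phi\|_k^2=\sum_{|I|\le k}\int_{\mathbb S^2}|D^I\Phi|^2$ and $\|\Phi\|=\|\Phi\|_0$. These are functions of $(u,v)$. One-forms are identified with their three components along the $\Omega_i$. We use
\begin{equation}\label{sob}
\begin{gathered}
\|\Phi\|_\infty\ls\|\Phi\|_2,\qquad \|\Phi\|_l\ls\|\Phi\|^{1-l/k}\|\Phi\|_k^{l/k}\quad(l\le k),\\
\|D^I\Phi\,D^J\Psi\|\ls\|\Phi\|_\infty\|\Psi\|_k+\|\Psi\|_\infty\|\Phi\|_k\quad(|I|+|J|\le k).
\end{gathered}
\end{equation}
The usual proofs need only Kato's inequality and integration by parts, so the constants do not depend on $A$. Define
\[
\begin{aligned}
z&=\|(\psi,\sD\psi,\rho^\circ,\sigma)\|_\infty,&Z_k&=\|(\psi,\sD\psi,\rho^\circ,\sigma)\|_k,\\
y&=\|(D_L\psi,\alpha)\|_\infty,&Y_k&=\|(D_L\psi,\alpha)\|_k+yZ_{k-1},\\
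\yb&=\|(D_\Lb\psi,\ab)\|_\infty,&\Yb_k&=\|(D_\Lb\psi,\ab)\|_k+\yb Z_{k-1}.
\end{aligned}
\]
Let $\cT_k$ consist of $D^I\psi$ for $|I|\le k$, and of $\Omega^I\rho^\circ,\Omega^I\sigma$ for $|I|\le k-1$. Then $\sum_{\cT_k}\|\Phi\|\approx Z_{k-1}$ and $\sum_{\cT_k}\|\Phi\|_1\approx Z_k$.

\begin{lemma}\label{lem:comm}
Let $2\le k\le N$, let $|q|\le\Lambda+1$, and let $z$ be small. Each $\Phi\in\cT_k$ satisfies an equation
\begin{equation}\label{split}
\cP\Phi=G=f+D_\Lb n,\qquad n=0\ \text{ for }x\le2,
\end{equation}
such that
\begin{gather}
Y_k\approx\sum_{\cT_k}\|D_L\Phi-n\|+yZ_{k-1},\qquad \|D_L\Phi\|\ls Y_k,\qquad \Yb_k\approx\sum_{\cT_k}\|D_\Lb\Phi\|+\yb Z_{k-1},\label{equiv}\\
\|G\|\ls y\Yb_{k-1}+\yb Y_{k-1}+VzZ_{k-1},\qquad \|n\|_1\ls zY_k+yZ_k,\label{Gn}\\
\|f\|\ls\|\ab\|_\infty Y_{k-1}+y\Yb_{k-1}+VzZ_k\qquad(x\ge3).\label{ffar}
\end{gather}
For $2\le x\le3$ we have $\|f\|\ls(y+\yb+z)(Y_k+\Yb_k+Z_k)$.
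\end{lemma}

\begin{proof}
We have $[D_L,D_\Omega]=i\alpha_\Omega$ and $[D_\Lb,D_\Omega]=i\ab_\Omega$. Also
\[
[\Delta_A,D_\Omega]\Phi=2i\sigma\,\mathrm{vol}(\sD\Phi,\Omega)+i(\Omega\cdot\nabla^\perp\sigma+\sigma\curl\Omega)\Phi .
\]
Hence $[\cP,D_\Omega]\Phi=iD_\Lb(\alpha_\Omega\Phi)+i\ab_\Omega D_L\Phi-V[\Delta_A+i\rho,D_\Omega]\Phi$. When we substitute \eqref{M2} for $\Lb\alpha$, the derivatives of $\rho$ and $\sigma$ cancel:
\[
[\cP,D_\Omega]\Phi=i\alpha_\Omega D_\Lb\Phi+i\ab_\Omega D_L\Phi-iV\big(2\sigma\,\mathrm{vol}(\sD\Phi,\Omega)+(\sigma\curl\Omega+j_\Omega)\Phi\big).
\]
Iterating this and using \eqref{sob} gives the bound on $G$ for $\Phi=D^I\psi$. Moving $D_L$ or $D_\Lb$ past $D^I$ produces products of $\alpha,\ab,\psi$ with at most $k-2$ derivatives. These are covered by the definitions of $Y_{k-1}$ and $\Yb_{k-1}$. For the other elements of $\cT_k$, use the last expressions in \eqref{FI}.

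Let $n_0=[D_L,D^I]\psi$ if $\Phi=D^I\psi$. Let $n_0=-\Omega^Ij_L^\circ$ if $\Phi=\Omega^I\rho^\circ$, and $n_0=0$ if $\Phi=\Omega^I\sigma$. By \eqref{sob},
\[
\|n_0\|\ls zY_{k-1}+yZ_{k-1},\qquad \|n_0\|_1\ls zY_k+yZ_k .
\]
In the three cases $D_L\Phi-n_0$ equals $D^ID_L\psi$, $-\Omega^I\dv\alpha$ and $\Omega^I\curl\alpha$. The elliptic estimate for $(\dv,\curl)$ on $\mathbb S^2$ gives \eqref{equiv} for $Y_k$. The proof for $\Yb_k$ is the same.

Applying $D^I$ to the first equation in \eqref{KG} shows that in the first case
\[
G-D_\Lb n_0=[D_\Lb,D^I]D_L\psi+V[D^I,\Delta_A+i\rho]\psi .
\]
In the other two cases $G-\Lb n_0$ equals $V\Omega^I\dv\sj$ and $-V\Omega^I\curl\sj$. All three obey the bound in \eqref{ffar}. Finally put $n=\chi_0(x)n_0$, where $\chi_0=0$ for $x\le2$ and $\chi_0=1$ for $x\ge3$. Then $f=\chi_0(G-D_\Lb n_0)+(1-\chi_0)G+\chi_0'n_0$.
\end{proof}

\subsection{Energies}
Let $\Phi$ solve an equation of the form \eqref{split}, and put $\Xi=D_L\Phi-n$. For $0<p<2$ define
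\begin{align*}
e_p&=r^p\|\Xi\|^2+r^{-2}\big(\|\sD\Phi\|^2+r^{-1}\|\Phi\|^2\big),\\
\eb_p&=\mu^{-1}\|D_\Lb\Phi\|^2+r^pV\big(\|\sD\Phi\|^2+r^{-1}\|\Phi\|^2\big),\\
B_p&=\zeta\big(\mu r^{p-1}\|\Xi\|^2+\mu^{-1}r^{-1-p}\|D_\Lb\Phi\|^2+r^{p-1}V\|\sD\Phi\|^2\big)+\one_{|x|\le1}\|D_x\Phi\|^2+r^{p-1}V\|\Phi\|^2,\\
\E_{p,b}[\Phi]&=\sup_u\int_1^{v_*}\tau^be_p\,dv+\sup_v\int_1^{u_*}\tau^b\eb_p\,du+\iint\tau^bB_p .
\end{align*}
The error density is
\begin{multline}\label{sp}
s_p=r^p\|f\|\|\Xi\|+\|G\|\big(\mu^{-1}\|D_\Lb\Phi\|+V\|\Phi\|\big)+r^{p-1}\|n\|_1^2\\
+V\big(r^p\|\alpha\|_\infty+\mu^{-1}\|\ab\|_\infty\big)\|\Phi\|\|\sD\Phi\| .
\end{multline}

\begin{proposition}\label{prop:energy}
Assume $|\rho|\le\Lambda+2$. For $0<p<2$ and real $b$,
\begin{multline}\label{energy}
\E_{p,b}\ls\int_{u=1}e_p\,dv+\int_{v=1}\eb_p\,du+\iint\tau^b\big(s_p+\zeta r^{p-1}V\|\Phi\|^2\big)\\
+\max(b,0)\iint\tau^{b-1}\big(e_p\one_{x>0}+\eb_p\one_{x<0}\big).
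\end{multline}
If $\Phi$ is uncharged, the term $\zeta r^{p-1}V\|\Phi\|^2$ and the last term of \eqref{sp} are absent. In both cases
\begin{equation}\label{nondeg}
\iint_{|x|\le1}\tau^b\|D_t\Phi\|^2\ls\E_{p,b}+\iint_{|x|\le2}\tau^b\big(\|\sD\Phi\|^2+\|G\|^2\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be the real inner product on $L^2(\mathbb S^2)$. Put $S=\|\sD\Phi\|^2$ and $H=\|\Phi\|^2$. The equation gives
\begin{align}
\Lb\|\Xi\|^2+V(LS+mLH)&=2\langle f+iV\rho\Phi,\Xi\rangle+2V\langle i\alpha\Phi+\sD n,\sD\Phi\rangle+2Vm\langle n,\Phi\rangle,\label{idL}\\
L\|D_\Lb\Phi\|^2+V(\Lb S+m\Lb H)&=2\langle G-iV\rho\Phi,D_\Lb\Phi\rangle+2V\langle i\ab\Phi,\sD\Phi\rangle,\label{idLb}\\
\tfrac12\Lb LH-\langle D_L\Phi,D_\Lb\Phi\rangle+V(S+mH)&=\langle G,\Phi\rangle.\label{id0}
\end{align}
In the uncharged case the terms containing $m,\rho,\alpha,\ab$ are absent, and $S\ge2H$.

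Multiply the three identities by functions $h,\hb,k$ of $x$ and add. Use $k\Lb LH=L(k\Lb H)-\Lb(k'H)-k''H$. The left side becomes
\[
\Lb e+L\eb+B-k\langle n,D_\Lb\Phi\rangle+\big(kVm-\tfrac12k''-((h-\hb)Vm)'\big)H,
\]
where
\begin{gather*}
e=h\|\Xi\|^2+\hb V(S+mH)-\tfrac12k'H,\qquad \eb=\hb\|D_\Lb\Phi\|^2+hV(S+mH)+\tfrac12k\Lb H,\\
B=h'\|\Xi\|^2-\hb'\|D_\Lb\Phi\|^2-((h-\hb)V)'S-k\big(\langle\Xi,D_\Lb\Phi\rangle-VS\big).
\end{gather*}

Choose smooth $h_0,\hb_0$ vanishing for $|x|\le1$, with
\[
(h_0,\hb_0)=(r^p,r^{-p})\ \text{ for }x\ge R,\qquad (h_0,\hb_0)=(V,r/V)\ \text{ for }x\le-R .
\]
If $R$ is large, their contribution to $B$ controls the first three terms of $B_p$ on $|x|\ge R$.

Next let $g_0$ be odd and nondecreasing, with $g_0'$ compactly supported and positive on $[-R,R]$. The triple $(h,\hb,k)=(g_0,-g_0,(2-\eta x^2)g_0')$ contributes
\[
g_0'\|\Xi-D_\Lb\Phi\|^2-2g_0V'S+\eta x^2g_0'\big(\langle\Xi,D_\Lb\Phi\rangle-VS\big).
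\]
For small $\eta$ this is nonnegative, and it controls the derivative terms of $B_p$ on $|x|\le R$. Add a large multiple of this triple to $(h_0,\hb_0,0)$. Then add a larger constant to both $h$ and $\hb$. We obtain $h\approx r^p$, $\hb\approx\mu^{-1}$, $e\approx e_p$ and $\eb\approx\eb_p$.

The terms containing $\rho$ sum to $2V\langle i\rho\Phi,h\Xi-\hb D_\Lb\Phi\rangle$. On $|x|\le1$ we have $h\Xi-\hb D_\Lb\Phi=O(|D_x\Phi|+|x||D_t\Phi|)$. So for every $\eta>0$ these terms are at most $\eta B_p+C_\eta r^{p-1}VH$. The terms containing $n$ are at most $\eta B_p+C_\eta r^{p-1}\|n\|_1^2$. Thus
\[
\Lb e+L\eb+c_0B_p\le C(s_p+r^{p-1}VH),\qquad c_0>0 .
\]
Let $\chi_\eta$ be a cutoff to $|x|\le2\eta$ which equals one for $|x|\le\eta$. Then
\[
-\partial_x(x\chi_\eta H)+\tfrac12\chi_\eta H\ls\one_{\eta\le|x|\le2\eta}H+\eta^2\one_{|x|\le1}\|D_x\Phi\|^2 .
\]
Adding a large multiple of this, with $\eta$ small, replaces $r^{p-1}VH$ by $\zeta r^{p-1}VH$. It changes $e,\eb$ by a small relative amount. Now multiply by $\tau^b$, use $\Lb\tau=\one_{x>0}$ and $L\tau=\one_{x<0}$, and integrate over subrectangles. This proves \eqref{energy}.

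In the uncharged case the only unfavourable term of order zero is $k''H$, which has compact support. To absorb it, add a large multiple of the triple $(C+g_1,C-g_1,2V)$, where $g_1=1/r_p-1/r$ and so $g_1'=V$. This contributes
\[
V\|\Xi-\Lb\Phi\|^2-2g_1V'S-V''H\ge(-4g_1V'-V'')H .
\]
It suffices to show that the coefficient is positive. With $s=r_p/r\in(0,2)$ we can write $\mu=1-\frac23(1+\iota)s+\frac12\iota s^2$ for some $0\le\iota<\frac12$. Put $\varsigma=s(1-\iota s)$. Then $(s^2\mu)_s=2(1-s)\varsigma$, and
\[
-4g_1V'-V''=r_p^{-2}V\big[4(1-s)^2\varsigma(2-\varsigma)-s^2\mu\,(s^2\mu)_{ss}\big].
\]
The bracket is positive because $0<s^2\mu\le\varsigma\le\frac32$ and $(s^2\mu)_{ss}<2(1-s)^2$. Here $\varsigma\le\frac32$ follows from $\mu>0$. The other two inequalities are linear in $\iota$ and can be checked at $\iota=0$ and $\iota=\frac12$.

For \eqref{nondeg}, note that $\langle D_L\Phi,D_\Lb\Phi\rangle=\|D_t\Phi\|^2-\|D_x\Phi\|^2$. Multiply \eqref{id0} by $\tau^b$ and by the square of a cutoff to $|x|\le2$, and integrate.
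\end{proof}

\subsection{Pointwise and transport estimates}

\begin{lemma}\label{lem:point}
For $b\ge0$,
\[
\|\Phi\|(u,v)\ls\tau^{-b/2}\Big(\E_{p,b}^{1/2}+\sup_{\Sigma_1}\|\Phi\|\Big)+\one_{x>0}\int_u^v\|D_L\Phi\|(u,v')\,dv' .
\]
Suppose moreover that $\frac12<b<1$, that $\E_{1+b,0}+\E_{b,b}+\sup_{\Sigma_1}\|\Phi\|^2\le\ep_1^2$, and that $\int\|n\|\,dv\le\ep_1u^{-1/2}$ for each $u$. Then
\[
\|\Phi\|\ls\ep_1\tau^{\frac12-b},\qquad \iint v^{2b-1}V\|\Phi\|^2\ls\ep_1^2 .
\]
\end{lemma}

\begin{proof}
At $x=0$ use the one dimensional Sobolev inequality on $\{\tau\}\times[\tau-1,\tau]$. If $\tau\le2$, integrate from the data instead. From $x=0$ integrate along the level set of $\tau$, noting that $\int\mu\,du\ls1$ on $x\le0$.

For the second part, estimate $\int\|\Xi\|\,dv$ by Cauchy--Schwarz. Use $\E_{b,b}$ where $r\le\tau$ and $\E_{1+b,0}$ where $r\ge\tau$. Finally, $r^b+\tau^br^{b-1}\gtrsim v^{2b-1}$.
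\end{proof}

\begin{lemma}\label{lem:transport}
Let $0<c<\frac14$. Suppose $0\le\vt\le\ep_1\tau^{-\frac12+c}$ and $\iint v^{1-2c}V\vt^2\le\ep_1^2$. Then $I=\int_1^uV\vt\,du'$ and $\underline I=\int_1^vV\vt\,dv'$ satisfy
\begin{equation}\label{transport}
\begin{aligned}
I&\ls\ep_1\tau^{\frac12+c}(rv)^{-1},&\qquad I&\le r^{-\frac12}v^{-\frac12+c}K(v),\\
\underline I&\ls\ep_1\mu\tau^{-\frac12+c},&\underline I&\le\mu^{\frac12}\tau^{-\frac12+c}\Kb(u),
\end{aligned}
\end{equation}
for functions $K,\Kb$ with $\|K\|_{L^2}+\|\Kb\|_{L^2}\ls\ep_1$.
\end{lemma}

\begin{proof}
Since $\Lb(1/r)=V$ and $\mu\approx e^{-\kappa_0x_-}$, for $a\ge0$ we have
\begin{equation}\label{elementary}
\int_1^uV\,du'\le\frac1r,\qquad \int_1^vr^{3/4}V\tau^{-a}\,dv'\ls\mu\tau^{-a}.
\end{equation}
The last three bounds follow, using Cauchy--Schwarz for those with $K$ and $\Kb$. For the first, split the integral at $u'=v/2$. Below this value $V\ls v^{-2}$, and above it $\tau\approx v$.
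\end{proof}

\section{Estimates on a Coulomb background}\label{sec:coulomb}

Fix an eigenvalue $\lambda=\ell(\ell+1)$. On the corresponding harmonics, the operator $\cP$ for the connection $A^Q$ is
\[
\cP_Q=(\partial_t+iQ/r)^2-\partial_x^2+V(\lambda+m).
\]

\begin{proposition}\label{prop:linear}
Let $0<b<2\gamma_0<1$ and $|Q|\le\Lambda+1$. Let $f$ be compactly supported in $\{\tau\ge1\}$, and let $w$ be the retarded solution of $\cP_Qw=f$. Then
\[
\Big(\iint_{\tau\ge1}v^bV|w|^2\Big)^{1/2}\ls\|f\|_*:=\int_{\mathbb R}\langle x_-\rangle r^{1/2}\big\|(\tau+|x|)^{\gamma_0}f(\cdot,x)\big\|_{L^2_\tau}\,dx .
\]
The constant depends on $\lambda$ and is uniform in $Q$. A term $f_0(\tau)\delta_0(x)$ is allowed in $f$. It contributes $\|\tau^{\gamma_0}f_0\|_{L^2}$ to $\|f\|_*$.
\end{proposition}

By complex conjugation we may assume $Q\ge0$. Solutions $e^{-i\omega t}w(x)$, with $\omega=\omega_1+i\omega_2$, satisfy
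\begin{equation}\label{ode}
w''+\big(P^2-V(\lambda+m)\big)w=0,\qquad P=\omega-Q/r,\qquad P'=QV .
\end{equation}
Put $\kappa=\min(|\omega|,1)$ and $\chi_\pm=w'\mp iPw$. We use the Jost solutions
\begin{equation}\label{jost}
\begin{aligned}
w_-&=e^{-i(\omega-Q)x}(1+O(\mu)),&\chi_-&=O(\mu)w_-&&(x\to-\infty),\\
w_+&=e^{i\omega x}r^{-iQ}\big(1+O((\kappa r)^{-1})\big),&\chi_+&=O(r^{-2})w_+&&(\kappa r\to\infty).
\end{aligned}
\end{equation}
They are constructed by the Liouville--Green method \cite[Chs.~6 and 7]{Ol}. One writes $w_\pm=e^{\pm i\int P}h_\pm$ and solves
\[
h_\pm''\pm2iPh_\pm'=V(\lambda+m\mp iQ)h_\pm
\]
by iteration from the corresponding end. For $w_+$ and $\omega$ near the real axis, one integrates along a vertical ray in the complex $r$-plane.

This has the following standard consequences. For some $c_0>0$, the functions $w_\pm$ are analytic in $\omega$ and continuous in $(\omega,Q)$ on $\{\omega\ne0,\ \omega_2\ge-c_0\kappa\}$. For $w_-$ the point $\omega=0$ is included. The expansions of $w_\pm$ are uniform in $\omega$ and $Q$. The Wronskian $\cW$ of $w_-$ and $w_+$ satisfies $|\cW|\approx|\omega|$ for large $|\omega|$.

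\subsection{A monotone current}

\begin{lemma}\label{lem:current}
If $\omega\ne0$ and $\omega_2\ge0$, then $\cW\ne0$.
\end{lemma}

\begin{proof}
First, $(\Im w'\overline w)'=-2\omega_2\Re P\,|w|^2$. Suppose $\omega_1\le0$, and that $\omega_1$ and $Q$ are not both zero. Then $\Re P<0$, and \eqref{jost} gives
\begin{equation}\label{flux}
\Im w_-'\overline{w_-}\ge0>\Im w_+'\overline{w_+}.
\end{equation}
If $\omega_1\ge Q/r_+$ and $\omega_1>0$, the reverse inequalities hold. If $\omega_1=Q=0$, then $w''=(\omega_2^2+V(\lambda+m))w$, which has no nonzero solution decaying at both ends. In all these cases $w_\pm$ are independent.

There remains the superradiant range $0<\omega_1<Q/r_+$. Put $r_0=Q/\omega_1>r_+$ and $\xi=1/r_0-1/r$, so that $\Re P=Q\xi$ and $\xi'=V$. For a solution $w$ define
\[
\cJ_\pm=\Re(\chi_\pm\overline w)+\xi\big(V^{-1}|\chi_\pm|^2-\lambda|w|^2\big).
\]
Equation \eqref{ode} says that $\chi_\pm'=\mp iP\chi_\pm+V(\lambda+m\mp iQ)w$. Writing $\chi_\pm\overline w=a_1+ia_2$, we find
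\begin{align*}
a_1'&=\pm2Q\xi a_2+V(\lambda+m)|w|^2+|\chi_\pm|^2,\\
(|\chi_\pm|^2)'&=\pm2\omega_2|\chi_\pm|^2+2V(\lambda+m)a_1\mp2QVa_2,\\
(|w|^2)'&=2a_1\mp2\omega_2|w|^2 .
\end{align*}
In $\cJ_\pm'$ the terms containing $a_2$ cancel. Using $V'/V=(m-2\mu)/r$, we get
\begin{equation}\label{Jprime}
\cJ_\pm'=\Big[\Big(\frac{2r}{r_0}-\frac{\xi rm}{\mu}\Big)|\chi_\pm|^2+2\xi m\Re(\chi_\pm\overline w)+Vm|w|^2\Big]\pm2\omega_2\xi\big(V^{-1}|\chi_\pm|^2+\lambda|w|^2\big).
\end{equation}
The Hermitian form in brackets has $Vm>0$, and its determinant is
\[
\frac{m\mu}{rr_0}\Big(2-\Big(\frac r{r_0}-1\Big)\frac m\mu\Big).
\]
This is positive, since by \eqref{mmu}
\[
\Big(\frac r{r_0}-1\Big)\frac m\mu\le\Big(\frac r{r_+}-1\Big)\frac m\mu=1+\frac{r_-}{r_+}\,\frac{r-r_+}{r-r_-}<2 .
\]
So $\cJ_-$ is strictly increasing on $r<r_0$, and $\cJ_+$ is strictly increasing on $r>r_0$. By \eqref{jost}, $\cJ_-[w_-]$ has a nonnegative limit at the horizon, and $\cJ_+[w_+]$ has a nonpositive limit at infinity. Therefore
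\begin{equation}\label{signs}
\cJ_-[w_-]>0\ \text{ for }r\le r_0,\qquad \cJ_+[w_+]<0\ \text{ for }r\ge r_0 .
\end{equation}
At $r_0$ we have $\cJ_\pm=\Re(w'\overline w)\pm\omega_2|w|^2$. Hence $\Re(w_-'\overline{w_-})>0>\Re(w_+'\overline{w_+})$ there, and $w_\pm$ are independent.
\end{proof}

\subsection{Low frequencies}
Put $\nu=\Re\sqrt{\lambda+\frac14-Q^2}$ and $R=1/|\omega|$. For $r_p\le r\le R$, the vector $X=r^{-1/2}(w,rw_r)$ satisfies
\[
r\partial_rX=\big(M_Q+O(r^{-1}+r/R)\big)X,
\]
where $M_Q$ is a constant matrix with eigenvalues $\pm\sqrt{\lambda+\frac14-Q^2}$. The error is integrable with respect to $dr/r$. By Gronwall's inequality, for each $\eta>0$ and all $r,r'\in[r_p,R]$,
\begin{equation}\label{propagator}
|X(r')|\ls_\eta\max(r/r',r'/r)^{\nu+\eta}|X(r)| .
\end{equation}
The constant is uniform in $Q$. By \eqref{jost}, $|X[w_-](r_p)|\approx1$ and $|X[w_+](R)|\approx R^{-1/2}$.

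\begin{lemma}\label{lem:wronskian}
For each $\eta>0$ we have $|\cW|\gtrsim_\eta R^{-\frac12+\nu-\eta}$ when $\omega_2\ge0$ and $0<|\omega|\le1$, uniformly in $Q\in[0,\Lambda+1]$.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{lem:current}, the bound fails along a sequence with $\omega\to0$, $Q\to Q_*$ and $\omega/|\omega|\to\hat\omega$. We first show that along this sequence
\begin{equation}\label{growth}
|X[w_-](r')|\gtrsim(r'/r)^{\nu-\eta}|X[w_-](r)|,\qquad r_p\le r\le r'\le R .
\end{equation}
If $\nu(Q_*)=0$, this follows from \eqref{propagator}. Let $\nu(Q_*)>0$. At $\omega=0$, formula \eqref{Jprime} holds with $r_0=\infty$, also when $Q=0$. It reads
\[
\cJ_-'=\frac m\mu\Big|\chi_--\frac\mu rw\Big|^2 .
\]
Suppose that $X[w_-]$ decayed at infinity for $(\omega,Q)=(0,Q_*)$. Then $\cJ_-[w_-]$ would increase from a nonnegative limit to zero. So $\chi_-=\mu w_-/r$, and $|w_-|$ would be a multiple of $r$. This is a contradiction.

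Hence $X[w_-]$ is asymptotic to the expanding eigendirection of $M_{Q_*}$. By continuity, for large fixed $C$ and far along the sequence, $X[w_-](C)$ lies in a cone about this direction. The cone is invariant on $[C,R/C]$, and in it the growth exponent is at least $\nu-\eta$. This proves \eqref{growth}.

Now use the variable $\varrho=r/R$. Normalize $w_-$ at $\varrho=1$, and multiply $w_+$ by a phase. Along a subsequence they converge in $C^1_{\rm loc}(0,\infty)$ to nonzero solutions $\tilde w_\pm$ of
\[
w_{\varrho\varrho}+\big((\hat\omega-Q_*/\varrho)^2-\lambda/\varrho^2\big)w=0,
\]
with $\tilde w_+\sim e^{i\hat\omega\varrho}\varrho^{-iQ_*}$ at infinity. By \eqref{growth} and the failure of the lower bound, $\tilde w_-$ is a multiple of $\tilde w_+$. The identities in the proof of Lemma \ref{lem:current} hold for the limit equation, with $\mu=1$ and $m=0$. After passing to a further subsequence there are three cases.

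If $Q_*=0$, then $\nu(Q_*)=\ell+\frac12$. We may assume $\eta<\frac12$, and then \eqref{growth} gives $\tilde w_-=o(\varrho^{1/2})$ at zero. But $\tilde w_+$ is a multiple of $\varrho^{1/2}H^{(1)}_{\ell+1/2}(\hat\omega\varrho)$, which is not $o(\varrho^{1/2})$.

If $Q_*>0$ and $\omega_1\le0$ along the sequence, \eqref{flux} gives $\Im\tilde w_-'\overline{\tilde w_-}\ge0$. The flux identity for the limit equation gives $\Im\tilde w_+'\overline{\tilde w_+}<0$.

If $Q_*>0$ and $\omega_1>0$, \eqref{signs} gives $\cJ_-[\tilde w_-]\ge0$ for $\varrho\le\varrho_0=Q_*/\Re\hat\omega$. Since $Q_*>0$, neither of $\chi_\pm$ can vanish on an interval. If $\varrho_0<\infty$, then \eqref{Jprime} gives $\cJ_+[\tilde w_+](\varrho_0)<0$. This is incompatible with $\cJ_-\le\cJ_+$ at $\varrho_0$. If $\varrho_0=\infty$, then $\hat\omega=i$ and $\tilde w_-$ decays exponentially. By \eqref{Jprime}, $\cJ_-[\tilde w_-]$ increases strictly to zero, so it is negative.

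Each case is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:linear}}
The Green's function is $\cG(\omega;x,x')=-w_-(x_<)w_+(x_>)/\cW$, where $x_<$ and $x_>$ are the smaller and the larger of $x,x'$. Put $\hat r=\min(r,1/\kappa)$. Fix a real $\omega\ne0$, and let $\omega'$ lie in the disc of radius $c_0\kappa/2$ about it. Then
\begin{gather*}
|w_-(\omega';x)|\ls\hat r^{\frac12+\nu+\eta}e^{|\Im\omega'||x|},\qquad
|e^{-i\omega'x_+}w_+(\omega';x)|\ls\langle x_-\rangle(\kappa\hat r)^{\frac12-\nu-\eta}e^{|\Im\omega'|x_-},\\
|\cW(\omega')|\ls\langle\omega\rangle\kappa^{\frac12-\nu-\eta},\qquad |\cW(\omega)|\gtrsim\langle\omega\rangle\kappa^{\frac12-\nu+\eta}.
\end{gather*}
The upper bounds follow from \eqref{propagator} on $r_p\le r\le1/\kappa$, and from the Liouville--Green bounds outside this interval. The factor $\langle x_-\rangle$ allows for linear growth toward the horizon when $\omega$ is near $Q$. The lower bound follows from Lemmas \ref{lem:current} and \ref{lem:wronskian}.

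Apply Cauchy's estimate to each factor, on a disc small enough that the exponentials are bounded. After renaming $\eta$, the function $\mathsf g=e^{-i\omega(|x|-|x'|)}\cG$ satisfies, for real $\omega$,
\begin{equation}\label{green}
|\mathsf g|+\frac{|\partial_\omega\mathsf g|}{\kappa^{-1}+|x'|+x_-}\ls\kappa^{-\eta}\langle x_-\rangle\langle x'_-\rangle(\hat r\hat r')^{1/2}.
\end{equation}
In the upper half plane $\cG$ is analytic. Locally uniformly in $x,x'$, it is $O(|\omega|^{-\eta})$ near zero and $O(|\omega|^{-1})$ at infinity. So in the Laplace representation of the retarded solution we may move the contour to the real axis. Since $t=2\tau+|x|$, this gives
\[
w(\cdot,x)=\int T_{\mathsf g(\cdot;x,x')}f(\cdot,x')\,dx',
\]
where $T_{\mathsf g}$ is the Fourier multiplier $\mathsf g$ in the variable $2\tau$.

We claim the following. Suppose $|\mathsf g|\le\kappa^{-\theta}$ and $|\partial_\omega\mathsf g|\le\kappa^{-\theta}(\kappa^{-1}+\Gamma)$, where $\Gamma\ge1$. If $a,\theta\ge0$ and $a+\theta<\gamma_0$, then
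\begin{equation}\label{multiplier}
\|\langle\tau\rangle^aT_{\mathsf g}f\|_{L^2}\ls\|(\langle\tau\rangle+\Gamma)^{\gamma_0}f\|_{L^2}.
\end{equation}
Split $\mathsf g$ into dyadic pieces $\mathsf g_\kappa$, with $\kappa\le1$. Interpolation between $a=0$ and $a=1$ gives
\[
\|\langle\tau\rangle^aT_{\mathsf g_\kappa}f\|_{L^2}\ls\kappa^{-\theta}\|(\langle\tau\rangle+\Gamma+\kappa^{-1})^af\|_{L^2}.
\]
The part of $f$ where $\langle\tau\rangle+\Gamma>\kappa^{-1}$ therefore contributes $\kappa^{\gamma_0-a-\theta}$ times the right side of \eqref{multiplier}. The other part has $L^1$ norm $\ls\kappa^{\gamma_0-1/2}\|\langle\tau\rangle^{\gamma_0}f\|_{L^2}$. Its smooth projection to frequencies $\ls\kappa$ is bounded by $\kappa\langle\kappa\tau\rangle^{-2}$ times this norm, so it contributes the same amount. Summing over $\kappa$ proves the claim.

In \eqref{green}, use $\hat r'\le r'$ and $\hat r^{1/2}\le r^{1/2-\theta_0}\kappa^{-\theta_0}$. Apply \eqref{multiplier} with $\Gamma=1+|x'|+x_-$, and then Minkowski's inequality. The choices $(a,\theta_0)=(b/2,\eta)$ and $(0,b/2+\eta)$ give, for small $\eta$,
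\[
\|\tau^{b/2}w(\cdot,x)\|_{L^2_\tau}+r^{b/2}\|w(\cdot,x)\|_{L^2_\tau}\ls\langle x_-\rangle^2r^{\frac12-\eta}\|f\|_* .
\]
Square this, multiply by $V$ and integrate in $x$. \qed

\section{The nonlinear estimates}\label{sec:proof}

We first consider case (i) of Theorem \ref{main}. Put $b=1-3\delta$ and $c=4\delta$, and take $N$ to be a large multiple of $1/\delta$. Let the solution be smooth on $\cR$. Assume that, for some $\ep\le\ep_1\le\ep^{3/4}$,
\begin{gather}
\sum_{\Phi\in\cT_N}\big(\E_{\frac14,0}+\E_{\frac54,-\frac34}\big)[\Phi]+\big(\E_{1+b,0}+\E_{b,b}\big)[\psi]\le\ep_1^2,\label{B1}\\
z+r^{5/4}y+\mu^{-1}\yb+|q-q(1,1)|\le\ep^{1/2}.\label{B2}
\end{gather}
We will show that the left side of \eqref{B1} is $\ls\ep^2+\ep_1^3$, and that the left side of \eqref{B2} is $\ls\ep_1$. By \eqref{data}, all the initial fluxes that occur below are $\ls\ep^2$.

\subsection*{Step 1: The scalar field}
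By \eqref{equiv}, $\|D_L\Phi\|\ls\sum_{\cT_N}\|\Xi\|+yZ_{N-1}$ for $\Phi\in\cT_N$. On $x\ge0$ we have $\int\|\Xi\|\,dv\ls\ep_1\tau^{3/8}$ and $\int y\,dv\ls1$. Lemma \ref{lem:point} and Gronwall's inequality give the first bound in
\begin{equation}\label{topweak}
Z_{N-1}\ls\ep_1\tau^{3/8},\qquad \iint r^{-3/4}VZ_{N-1}^2\ls\ep_1^2 .
\end{equation}
The second bound is part of \eqref{B1}.

Apply the second part of Lemma \ref{lem:point} to $\psi$, and interpolate with \eqref{topweak} using $r\ls v$. For $\vt_0=\|\psi\|_4$ we obtain
\begin{equation}\label{theta0}
\vt_0\ls\ep_1\tau^{-\frac12+c},\qquad \iint v^{1-2c}V\vt_0^2\ls\ep_1^2 .
\end{equation}
The right sides of \eqref{KG} are pointwise $O(V\vt_0)$. We integrate these equations from $\Sigma_1$ and use Lemma \ref{lem:transport}. It follows that
\[
y_0=\|D_L\psi\|_\infty,\qquad \yb_0=\|D_\Lb\psi\|_\infty
\]
obey the bounds \eqref{transport} for $I$ and $\underline I$ respectively. The data terms $\ep v^{-2}$ and $\ep\mu(u,1)$ obey the same bounds.

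By \eqref{M1}, $|Lq|\ls\vt_0y_0$ and $|\Lb q|\ls\vt_0\yb_0$. Integrate these along two null segments joining $(u,v)$ to $(u_*,v_*)$. Where $\tau$ is constant on a segment, use the pointwise bounds in \eqref{transport}. Where $\tau$ varies, use the bounds with $K$ and $\Kb$ on dyadic intervals. This gives
\begin{equation}\label{charge}
|q-Q|\ls\ep_1^2\tau^{-\frac12+2c},\qquad Q:=q(u_*,v_*).
\end{equation}

\subsection*{Step 2: The Maxwell field}
Let $\Phi$ be the projection of $\rho^\circ$ or $\sigma$ to the spherical harmonics of degree $\ell\ge1$. Split its source as in Lemma \ref{lem:comm}. By \eqref{FI},
\[
\|G\|\ls y_0\yb_0+V\vt_0^2,\qquad \|n\|_1\ls\ell\vt_0y_0,\qquad \|f\|\ls y_0\yb_0+V\vt_0^2+\one_{2\le x\le3}\vt_0y_0 .
\]
For $0<p$, $0\le\beta$ and $p+\beta\le2-5c$, we claim that
\begin{equation}\label{Msource}
\iint\tau^\beta\Big(\mu^{-1}r^{p+1}y_0^2\yb_0^2+r^{p-1}V\vt_0^4+\one_{x\ge2}\,r^{p-1}\vt_0^2y_0^2\Big)\ls\ep_1^4 .
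\end{equation}
It suffices to show that, without $\tau^\beta$, each term contributes $\ls\ep_1^4T^{p-2+4c}$ on $\tau\approx T$.

For the first term on $x\ge0$, use $\int r^{p+1}y_0^2\,dv\ls\ep_1^2T^{p-1+2c}$ and $\yb_0^2\ls T^{-1+2c}\Kb(u)^2$. On $x\le0$, use $\mu^{-1}\yb_0^2\ls\ep_1^2\mu T^{-1+2c}$ and $y_0^2\ls T^{-1+2c}K(v)^2$. For the second term use \eqref{theta0} and $r^{p-1}\ls T^{p-1+2c}v^{1-2c}$. For the third use $y_0^2\le r^{-1}v^{-1+2c}K(v)^2$ and $\int_{u\approx T,\,x\ge2}r^{p-2}\,du\ls T^{p-1+2c}v^{1-2c}$. This proves \eqref{Msource}.

Since $\|\nabla\Phi\|^2=\ell(\ell+1)\|\Phi\|^2$, estimate \eqref{nondeg} removes the factor $\zeta$ from $B_p$ at the cost of $\ell^2$. We may therefore absorb $s_p$ by Cauchy--Schwarz, leaving a power of $\ell$ times \eqref{Msource}. Apply Proposition \ref{prop:energy} successively with
\[
(p,\beta)=(2-5c,\,0),\qquad(1-5c,\,1),\qquad(\tfrac14,\,\tfrac74-5c).
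\]
In the second application, the last term of \eqref{energy} is controlled by the nondegenerate bulk from the first. In the third it is controlled by the first two, because $r^{1/4}\tau^{3/4-5c}\le r^{1-5c}+\tau r^{-5c}$. So all three energies are $\ls\ell^{C}\ep_1^2$, where $C$ is an absolute constant.

Apply Lemma \ref{lem:point} with exponent $1-5c$. Its hypothesis on $n$ follows from Step 1. Sum over $\ell$ in a fixed negative Sobolev space on $\mathbb S^2$, and interpolate with \eqref{topweak}. Put $\vt_1=\|(\rho^\circ,\sigma)\|_4$ and $\vt=\vt_0+\vt_1$. Since $\gamma=\frac12-6c$, we find
\begin{equation}\label{theta}
z\ls\vt\ls\ep_1\tau^{-\gamma},\qquad \iint v^{2\gamma}V\vt^2\ls\ep_1^2,\qquad \iint\tau^{3/2}r^{-3/4}V(\vt_1+\vt_0^2)^2\ls\ep_1^2 .
\end{equation}
The term $\vt_0^2$ in the last bound is handled by \eqref{theta0}.

The right sides of \eqref{M2} are $O(V(\vt_1+\vt_0^2))$. Lemma \ref{lem:transport} and \eqref{data} now give, with new functions $K,\Kb$ of $L^2$ norm $\ls\ep_1$,
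\begin{equation}\label{ybounds}
y\ls\ep_1r^{-1}v^{-\gamma},\quad y\le r^{-\frac12}v^{-\gamma}K(v),\quad \yb\ls\ep_1\mu\tau^{-\gamma},\quad \yb\le\mu^{\frac12}\tau^{-\gamma}\Kb(u).
\end{equation}
Together with \eqref{charge} and \eqref{theta}, this improves \eqref{B2}.

Finally put $\underline a(u)=\sup_v\|\ab\|_\infty$. The last bound in \eqref{theta}, Cauchy--Schwarz and \eqref{elementary} give $\int u^{3/2}\underline a^2\,du\ls\ep_1^2$. Hence
\begin{equation}\label{abL1}
\int_u^{u_*}\underline a\,du'\ls\ep_1u^{-1/4}.
\end{equation}

\subsection*{Step 3: The low spherical harmonics}
This is the only step of the bootstrap that uses a gauge. Write $A=A^Q+a$, with $Q$ as in \eqref{charge}, and let $T=\min(u_*,v_*)$.

On the sphere $(T,v_*)$ take the angular part $\slashed a$ of $a$ to be divergence free. On $\{v=v_*,\ u\le T\}$ impose $a_\Lb=0$. Then transport the gauge along the level sets of $\tau$, so that $a_L=0$ for $x>0$ and $a_\Lb=0$ for $x<0$. The gauge function is continuous and piecewise smooth. We have $a=a_\tau\,d\tau+\slashed a$ with continuous coefficients, and
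\[
La_\tau=-2V(\rho-Q),\ \ L\slashed a=\alpha\quad(x>0),\qquad \Lb a_\tau=2V(\rho-Q),\ \ \Lb\slashed a=\ab\quad(x<0).
\]
Also $a_\tau=0$ and $\Lb\slashed a=\ab$ on $\{v=v_*,\ u\le T\}$. From \eqref{charge} and \eqref{theta}--\eqref{abL1} we get
\begin{equation}\label{gauge}
r|a_\tau|+|\slashed a|+|\rho-Q|\ls\ep_1\tau^{-1/4}.
\end{equation}

Let $w$ be the coefficient of $\psi$ along a fixed spherical harmonic. For $x>0$, \eqref{KG} shows that $\cP_Qw$ is the corresponding coefficient of
\[
V(\Delta_A-\Delta)\psi+iV(\rho-Q)\psi-ia_\tau D_L\psi .
\]
For $x<0$ the last two terms are replaced by $-iV(\rho-Q)\psi-ia_\tau D_\Lb\psi$. Since $D_x\psi$ is continuous, $\partial_x\psi$ jumps by $ia_\tau\psi$ at $x=0$. After one integration by parts on the sphere, $\cP_Qw=f$ with
\[
|f|\ls\ep_1\tau^{-1/4}\big(V\vt_0+r^{-1}y_0\one_{x>0}+\yb_0\one_{x<0}+\|\psi\|\,\delta_0(x)\big).
\]
Extend $f$ by zero outside $\cR$, and fix $\gamma_0\in(\frac b2,\frac12)$. We claim that $\|f\|_*\ls\ep_1^2$.

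On $\{x>0,\ r\ge\tau\}$ the pointwise bounds of Step 1 give $|f|\ls\ep_1^2\tau^{-3/4+c}r^{-2}$. This suffices, since $r^{\gamma_0-3/2}$ is integrable.

Elsewhere $(\tau+|x|)^{\gamma_0}\tau^{-1/4}\ls\langle x_-\rangle\tau^{1/4}$. The term $V\vt_0$ is handled by Cauchy--Schwarz in $x$ and the bound $\iint r^{1/4}\tau^{1/2}V\vt_0^2\ls\ep_1^2$. For the next two terms use
\[
r^{-1/2}\tau^{1/4}y_0\le r^{-5/4+c}K(v),\qquad \tau^{1/4}\yb_0\le\mu^{1/2}\Kb(u).
\]
For the last term use $\|\psi\|(\tau,\tau)\ls\int_{\tau-1}^\tau(\vt_0+y_0)(\tau,v)\,dv$ when $\tau\ge2$, and \eqref{theta0} when $\tau\le2$. This proves the claim.

To remove the data, let $w^0$ solve $\cP_Qw^0=0$ with the same values as $w$ on $\Sigma_1\cap\cR$. On $\tau\le2$, integration of the equation and Gronwall's inequality in $\tau$ give $|w^0|\ls\ep$. They also give
\[
|D^Q_Lw^0|\one_{x>0}+|D^Q_\Lb w^0|\one_{x<0}\ls\ep V,\qquad D^Q=\partial+iA^Q .
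\]
Let $\chi(\tau)$ equal one near $\tau=1$ and vanish for $\tau\ge2$. Then $|\cP_Q(\chi w^0)|\ls\ep\one_{\tau\le2}(V+\delta_0)$, which has norm $\|\cdot\|_*\ls\ep$. The function $w-\chi w^0$ vanishes on $\Sigma_1$, so on $\cR$ it is the retarded solution with source $f-\cP_Q(\chi w^0)$. Let $\Pi$ be the projection to degrees at most a fixed $\ell_0$. Proposition \ref{prop:linear} gives
\begin{equation}\label{lowmodes}
\iint v^bV\|\Pi\psi\|^2\ls_{\ell_0}\ep^2+\ep_1^4 .
\end{equation}

By \eqref{gauge}, $\|\psi\|^2\ls\|\Pi\psi\|^2+\ell_0^{-2}\|\sD\psi\|^2$. Apply Proposition \ref{prop:energy} to $\psi$ with $G=n=0$ and $(p,\beta)=(1+b,0)$ or $(b,b)$. In both cases $\tau^\beta r^{p-1}\ls v^b$. For large $\ell_0$ the term $\zeta r^{p-1}V\|\psi\|^2$ is absorbed, up to \eqref{lowmodes}. By \eqref{ybounds}, $\tau^\beta s_p\ls\ep_1v^{1-2c}V\vt_0^2$. For $(p,\beta)=(b,b)$ we bound the last term of \eqref{energy} by $B_{1+b}$ and \eqref{nondeg}. Thus
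\begin{equation}\label{loworder}
\E_{1+b,0}[\psi]\ls\ep^2+\ep_1^3,\qquad \E_{b,b}[\psi]\ls\ep^2+\ep_1^3+\iint_{|x|\le2}\|\sD\psi\|^2 .
\end{equation}

\subsection*{Step 4: The top order energy}
Put $\hh=r^{1/4}+\tau^{-3/4}r^{5/4}$ and
\[
\mathcal B_k=\mu\frac\hh rY_k^2+\mu^{-1}r^{-5/4}\Yb_k^2+\frac\hh rVZ_k^2 .
\]
We first show that
\begin{equation}\label{topnorms}
\sup_u\int\big(\hh Y_N^2+r^{-2}Z_N^2\big)dv+\sup_v\int\mu^{-1}\Yb_N^2\,du+\iint\big(\zeta\mathcal B_N+\mathcal B_{N-1}\big)\ls\ep_1^2 .
\end{equation}
In view of \eqref{B1} and \eqref{equiv}, three points need checking.

The first is the term $r^{-2}\|\psi\|^2$ on $x\ge0$, which is bounded by \eqref{theta0}. The second is the contribution of $yZ_{N-1}$ and $\yb Z_{N-1}$. On $x\le0$ these are controlled by the terms of order zero in the energy. On $x\ge0$ we use \eqref{topweak}, $y\ls r^{-1}$, and
\begin{equation}\label{useful}
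\int_{x\ge0}\tau^{3/4}\hh y^2\,dv\ls\ep_1^2,\qquad \int\sup_v\big(\tau^{3/4}\yb^2\big)\,du\ls\ep_1^2,
\end{equation}
which follow from \eqref{ybounds}. The third point is the control of $\mathcal B_{N-1}$ on $|x|\le1$. For this apply \eqref{nondeg} to $\cT_{N-1}$. The term $\|G\|^2$ is absorbed by \eqref{Gn} and \eqref{B2}. This proves \eqref{topnorms}.

We now show that for each $\Phi\in\cT_N$
\begin{equation}\label{errors}
\iint\big(s_{1/4}+\tau^{-3/4}s_{5/4}\big)\ls\ep_1^3 .
\end{equation}

\subsubsection*{The region $x\le-1$ or $1\le x\le3$} Here $r\approx1$ and $\zeta=1$. We have $y+z\ls\ep_1$ and $\yb\ls\ep_1\mu$. Lemma \ref{lem:comm} gives $\|f\|+\|G\|\ls\ep_1(\Yb_N+\mu Y_N+\mu Z_N)$. So the integrand is $\ls\ep_1\mathcal B_N$.

\subsubsection*{The region $x\ge3$} Insert \eqref{Gn} and \eqref{ffar} into \eqref{sp}. Since $z\ls\ep_1$, $y\ls\ep_1r^{-11/8}$ and $\yb\ls\ep_1$, every term is $\ls\ep_1\mathcal B_N$ except
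\[
\underline a\,\big(\hh Y_N^2+r^{-2}Z_N^2\big),\qquad \yb\,Y_N\Yb_N,\qquad \hh\,y\,Y_N\Yb_N .
\]
The first is bounded by \eqref{abL1} and the flux in \eqref{topnorms}. For the second, Cauchy--Schwarz, $r^{5/4}\le\tau^{3/4}\hh$ and \eqref{useful} give
\[
\iint\yb\,Y_N\Yb_N\le\Big(\iint r^{-5/4}\Yb_N^2\Big)^{1/2}\Big(\iint\tau^{3/4}\yb^2\,\hh Y_N^2\Big)^{1/2}\ls\ep_1^3 .
\]
For the third, where $r\le\tau$ we have $\hh\ls r^{1/2}$, and the term is again $\ls\ep_1\mathcal B_N$. Where $r\ge\tau$ we have $\tau^{9/8}\hh y^2\ls\ep_1^2r^{-5/4}$. So this part is at most
\[
\Big(\iint\tau^{-9/8}\hh Y_N^2\Big)^{1/2}\Big(\iint\tau^{9/8}\hh y^2\,\Yb_N^2\Big)^{1/2}\ls\ep_1^3 .
\]

\subsubsection*{The region $|x|\le1$} Here $f=G$ and $n=0$, and the integrand is
\[
\ls(y+\yb+z)\,\mathcal B_{N-1}^{1/2}\,(Y_N+\Yb_N+Z_N).
\]
Let $\mathsf m(s)$ be the supremum of $y+\yb+z$ over $\{|x|\le1,\ |\tau-s|\le1\}\cap\cR$. Suppose that $\|\mathsf m\|_{L^2}\ls\ep_1$. Apply Cauchy--Schwarz first along the outgoing cones, for $Y_N$ and $Z_N$, or along the incoming cones, for $\Yb_N$. Then apply it in the remaining variable. By \eqref{topnorms} the result is $\ls\ep_1^3$.

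It remains to bound $\mathsf m$. On a unit square in $\cR$, any smooth function $H$ satisfies
\[
\sup|H|\ls\iint\big(|H|+|LH|+|\Lb H|+|\Lb LH|\big),
\]
the integral being over the square. Take $H=\|\Phi\|^2$, where $\Phi$ is one of the scalars that make up $\vt$. By \eqref{id0} and \eqref{Gn}, the integrand is $\ls\vt^2+Y_{N-1}^2+\Yb_{N-1}^2+VZ_{N-1}^2$. After multiplication by $V$, this is integrable over $\cR$ by \eqref{theta} and \eqref{topnorms}.

Let $\vt^\sharp(u,v)$ be the supremum of $\vt$ over the points of $\cR$ within distance $4$ of $(u,v)$. Use the unit square to the past of each such point, or \eqref{theta} if $\tau\le2$. We obtain $\int_{\mathbb R^2}V(\vt^\sharp)^2\,du\,dv\ls\ep_1^2$. The transport equations \eqref{KG} and \eqref{M2} give
\[
\mathsf m(s)\ls\ep s^{-1}+\int V\vt^\sharp(u,s)\,du+\int V\vt^\sharp(s,v)\,dv .
\]
Hence $\|\mathsf m\|_{L^2}\ls\ep_1$, which completes the proof of \eqref{errors}.

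\smallskip
Apply Proposition \ref{prop:energy} to all $\Phi\in\cT_N$, with $(p,\beta)=(\frac14,0)$ and $(\frac54,-\frac34)$. The last term of \eqref{energy} is absent. The remainder of order zero occurs only for the charged scalars, and by \eqref{sob} it is bounded by
\[
\iint\zeta\frac\hh rV\|\psi\|_N^2\le\eta\iint\zeta\frac\hh rV\|\psi\|_{N+1}^2+C_\eta\iint r^bV\|\psi\|^2 .
\]
The first term is absorbed. The second is controlled by the first bound in \eqref{loworder}. So the sum over $\cT_N$ in \eqref{B1} is $\ls\ep^2+\ep_1^3$. This sum controls $\iint_{|x|\le2}\|\sD\psi\|^2$. By \eqref{loworder}, the whole left side of \eqref{B1} is $\ls\ep^2+\ep_1^3$.

\subsection*{Step 5: End of the proof in case (i)}
Take $\ep_1=\ep^{3/4}$, and let a rectangle grow continuously from $(1,1)$. Steps 1--4 show that \eqref{B1} and \eqref{B2} hold on every rectangle where the solution is smooth. They then show that \eqref{B1} holds with $\ep_1=C\ep$. Steps 1 and 2, with this value of $\ep_1$, give \eqref{decay} and \eqref{integrated} on the rectangle, with $q(u_*,v_*)$ in place of $Q_\infty$.

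Suppose that the solution did not extend to all of $\cD$. Then there would be a sphere, possibly on the horizon, such that the solution is smooth on its causal past with the sphere removed. There $F$, $\phi$ and $D\phi$ are bounded in a frame that is regular at the horizon.

The pair $(F,D\phi)$ satisfies covariant wave equations whose sources are polynomial in $F,\phi,D\phi$. The standard energy and Moser estimates therefore bound all covariant derivatives. Local existence for the Cauchy problem then extends the solution across the sphere; this is the usual continuation argument, cf.\ \cite{EM}. So the solution is global. By \eqref{charge}, $q(u_*,v_*)$ has a limit $Q_\infty$ as $u_*,v_*\to\infty$, and $|Q_\infty-q(1,1)|\ls\ep^2$. This proves case (i).

\subsection*{Step 6: Case (ii)}
The metric $r^{-2}g$ extends smoothly across the horizon in the coordinates $(v,r)$, and across null infinity in the coordinates $(u,1/r)$. With respect to this metric, \eqref{MKG} reads
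\[
\nabla^aF_{ab}=\Im(\overline\psi D_b\psi),\qquad D^aD_a\psi=m\psi .
\]
The coefficients are smooth across both boundaries, and so are the Coulomb fields. The vector fields $V^{-1}L$ near null infinity and $\mu^{-1}\Lb$ near the horizon are smooth as well.

By finite speed of propagation, the solutions are Coulomb in the domains of dependence of the two ends of $\{t=0\}\setminus\mathcal K$. Within these domains, bend $\{t=0\}$ into a compact spacelike hypersurface that crosses the future horizon and future null infinity. For every $T\ge1$, the closure of the region between this hypersurface and $\{\tau=T\}$ is a compact part of its domain of dependence.

In particular $F^0$ is smooth on this closure. So the left side of \eqref{data} is finite for all angular derivatives of $F^0$, for any values of $N$ and $\delta$. The equations are linear when $\phi=0$. Apply case (i), with $\delta/100$ in place of $\delta$, to small multiples of $F^0$ and of its angular derivatives. By \eqref{decay}, the left side of \eqref{data} for $F^0$, evaluated on $\{\tau=T\}$, is $O(T^{-\delta/2})$. The charge of $F^0$ is constant.

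Fix $T$ so that this quantity is less than half the threshold of case (i), with $\Lambda$ exceeding the absolute value of that charge by one. We now use Cauchy stability on the compact region above, in Lorenz gauge for $r^{-2}g$. Data sufficiently close to those of $(0,A^0)$ give a solution up to $\{\tau=T\}$. Its gauge invariant quantities are close to those of $(0,A^0)$, together with $N+1$ derivatives. After a time translation, case (i) applies from $\{\tau=T\}$. The estimates for $1\le\tau\le T$ follow from compactness. This completes the proof of Theorem \ref{main}. \qed

\section{Conclusions}
On a subextremal Reissner--Nordstr\"om background, superradiance does not destabilize the MKG system at any value of the charge. A small scalar field changes the charge by a quadratic amount, and the solution converges to a Coulomb field at a polynomial rate. In case (ii) the Maxwell field need not be small.

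Large scalar fields, extremal black holes and the coupling to the Einstein equations are not covered. We have also not tried to optimize the pointwise rates at fixed $r$, or those for $D_\Lb\psi$ and $\ab$.

\begin{thebibliography}{99}
\bibitem{BH} N. Besset and D. H\"afner, \emph{Existence of exponentially growing finite energy solutions for the charged Klein--Gordon equation on the De Sitter--Kerr--Newman metric}, J. Hyperbolic Differ. Equ. 18 (2021).
\bibitem{BMS} L. Bieri, S. Miao and S. Shahshahani, \emph{Asymptotic properties of solutions of the Maxwell Klein Gordon equation with small data}, Comm. Anal. Geom. 25 (2017); arXiv:1408.2550.
\bibitem{Bl} P. Blue, \emph{Decay of the Maxwell field on the Schwarzschild manifold}, J. Hyperbolic Differ. Equ. 5 (2008).
\bibitem{BS} P. Blue and J. Sterbenz, \emph{Uniform decay of local energy and the semi-linear wave equation on Schwarzschild space}, Comm. Math. Phys. 268 (2006).
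\bibitem{DR1} M. Dafermos and I. Rodnianski, \emph{The red-shift effect and radiation decay on black hole spacetimes}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{DR2} M. Dafermos and I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics, World Scientific, 2010.
\bibitem{DRS} M. Dafermos, I. Rodnianski and Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III}, Ann. of Math. 183 (2016).
\bibitem{EM} D. Eardley and V. Moncrief, \emph{The global existence of Yang--Mills--Higgs fields in 4-dimensional Minkowski space I, II}, Comm. Math. Phys. 83 (1982).
\bibitem{FI} E. Fackerell and J. Ipser, \emph{Weak electromagnetic fields around a rotating black hole}, Phys. Rev. D 5 (1972).
\bibitem{Ga1} D. Gajic, \emph{Charged scalar fields on Reissner--Nordstr\"om spacetimes I: integrated energy estimates}, arXiv:2603.28874.
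\bibitem{Ga2} D. Gajic, \emph{Charged scalar fields on Reissner--Nordstr\"om spacetimes II: late-time tails and instabilities}, arXiv:2603.28861.
\bibitem{GMA} B. E. Gunara, Mulyanto and F. T. Akbar, \emph{Coulomb sectors and scattering for Maxwell--Higgs fields on Schwarzschild and slowly rotating Kerr backgrounds}, arXiv:2603.04202.
\bibitem{Ho} S. Hod, \emph{No-bomb theorem for charged Reissner--Nordstr\"om black holes}, arXiv:1304.6474.
\bibitem{HP} S. Hod and T. Piran, \emph{Late-time evolution of charged gravitational collapse and decay of charged scalar hair I, II}, Phys. Rev. D 58 (1998).
\bibitem{KL} C. Kauffman and H. Lindblad, \emph{Global stability of Minkowski space for the Einstein--Maxwell--Klein--Gordon system in generalized wave coordinates}, Ann. Henri Poincar\'e 24 (2023).
\bibitem{LS} H. Lindblad and J. Sterbenz, \emph{Global stability for charged-scalar fields on Minkowski space}, Int. Math. Res. Pap. (2006).
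\bibitem{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{Pa} F. Pasqualotto, \emph{Nonlinear stability for the Maxwell--Born--Infeld system on a Schwarzschild background}, Ann. PDE 5 (2019).
\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Local energy decay for Maxwell fields part I: spherically symmetric black-hole backgrounds}, Int. Math. Res. Not. (2015).
\bibitem{VdM} M. Van de Moortel, \emph{Decay of weakly charged solutions for the spherically symmetric Maxwell-Charged-Scalar-Field equations on a Reissner--Nordstr\"om exterior space-time}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022); arXiv:1804.04297.
\bibitem{Wh} B. Whiting, \emph{Mode stability of the Kerr black hole}, J. Math. Phys. 30 (1989).
\bibitem{Ya} S. Yang, \emph{Decay of solutions of Maxwell--Klein--Gordon equations with arbitrary Maxwell field}, Anal. PDE 9 (2016).
\bibitem{YY} S. Yang and P. Yu, \emph{On global dynamics of the Maxwell--Klein--Gordon equations}, Camb. J. Math. 7 (2019).
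\end{thebibliography}
\end{document}
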